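\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
\newcommand{\bM}{\mathbf M}\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}\newcommand{\cM}{\mathcal M}
\newcommand{\fS}{\mathfrak S}\newcommand{\fW}{\mathfrak W}\newcommand{\fp}{\mathfrak p}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
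\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\gr}{\operatorname{gr}}

\title{\textbf{Coulomb branches of orthosymplectic quiver gauge theories
and fixed loci of involutions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We identify the Coulomb branch of an orthosymplectic quiver gauge theory, up to
normalization and an explicit finite group, with a component of the fixed locus
of an involution on the Coulomb branch of a unitary quiver gauge theory. The
graph is any bipartite graph, subject to a numerical condition at vertices of
valency at least three. In type $ADE$ we obtain fixed loci in affine Grassmannian
slices. For good chains we obtain Slodowy slices in orthogonal and symplectic
nilpotent orbit closures.
\end{abstract}

\section{Introduction}

The purpose of this paper is to determine Coulomb branches of
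\emph{orthosymplectic} quiver gauge theories, in which orthogonal and symplectic
groups alternate along a graph. We do it by comparing them with unitary theories
on the same graph.

We start with the background. Braverman, Finkelberg and Nakajima \cite{BFN1}
defined the Coulomb branch of a reductive group $G$ and a symplectic
representation of the form $\bM=\bN\oplus\bN^*$. For unitary quivers it is a
generalized affine Grassmannian slice in type $ADE$ \cite{BFN2}, and a Cherkis bow
variety in affine type $A$ \cite{NT}. The representation of an orthosymplectic
theory is usually not of this form. Its Coulomb branch was defined later
\cite{BDFRT,Te}, and we use the definition in \cite{BDFRT}.

Let $Q$ be a finite graph without loops, with vertex set $I$. Multiple edges are
allowed, and a sum or product over $j\sim i$ runs over the edges at $i$. For an
orthosymplectic theory we divide the vertices into orthogonal and symplectic
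ones, so that each edge joins vertices of different types. At each vertex we take
a vector space $V_i$ with a form of that type, and a space $F_i$ with a form of
the other type. Either may be zero. We put
\[
 G=\prod_{i\text{ orth.}}\SO(V_i)\times\prod_{i\text{ symp.}}\Sp(V_i),\qquad
 \bM=\bigoplus_{\text{edges }ij}V_i\otimes V_j\oplus\bigoplus_iV_i\otimes F_i.
\]
Let $g_i=\dim F_i+\#\{j\sim i\mid \dim V_j\text{ is odd}\}$. We assume that $g_i$
is even. This is automatic at an orthogonal vertex, and is the anomaly
cancellation condition at a symplectic one. Let $\cM_C$ be the Coulomb branch. We
attach two integers to each vertex:
\begin{equation}\label{eq:osp}
 k_i=\Big\lfloor\frac{\dim V_i}2\Big\rfloor,\qquad
 m_i=\begin{cases}g_i/2&\text{for a symplectic group},\\
 g_i/2+1&\text{for an odd orthogonal group},\\
 g_i/2+2&\text{for an even orthogonal group}.\end{cases}
\end{equation}

On the other side, let $\cM(\bv,\bw)$ be the Coulomb branch of the unitary theory
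on $Q$ with gauge group $\prod\GL(\bv_i)$ and framing $\bw$. We call $(\bv,\bw)$
\emph{admissible} if every $\bw_i+\sum_{j\sim i}\bv_j$ is even and no two adjacent
vertices both have odd $\bv$. Then $\cM(\bv,\bw)$ has an involution $\tau$
(\S\ref{ss:tau}). Let $o_i=\#\{j\sim i\mid\bv_j\text{ is odd}\}$, and put
\begin{equation}\label{eq:unit}
 k_i=\Big\lfloor\frac{\bv_i}2\Big\rfloor,\qquad
 2m_i=\begin{cases}\bw_i&\text{if $\bv_i$ is odd},\\
 \bw_i+o_i+2&\text{if $\bv_i$ is even}.\end{cases}
\end{equation}
An admissible pair is a \emph{partner} of the orthosymplectic theory if
\eqref{eq:osp} and \eqref{eq:unit} give the same numbers. Write $|k|=\sum k_i$.
Let $I_e$ be the set of even orthogonal vertices with $k_i>0$, and let
\[
 \Gamma=\Big\{\gamma\in(\ZZ/2)^{I_e}\ \Big|\
 \sum_{j\sim i,\ j\in I_e}\gamma_j=0\text{ for all $i$ with }m_i=0\Big\}.
\]

\begin{Theorem}\label{thm:main}
Let $(\bv,\bw)$ be a partner of an orthosymplectic theory.

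\textup{(1)} The fixed locus $\cM(\bv,\bw)^\tau$ has dimension $2|k|$. Its
irreducible components of this dimension are isomorphic to each other.

\textup{(2)} There are an action of $\Gamma$ on $\cM_C$ and a finite morphism from
$\cM_C$ onto such a component $Z$, which identifies $\cM_C/\Gamma$ with the
normalization of $Z$.
\end{Theorem}

The proof also recovers $\cM_C$ itself: it is the normalization of $Z$ in the
field obtained by adjoining the Pfaffians of the groups $\SO(V_j)$, $j\in I_e$.

To find a partner, take $\bv_i$ odd exactly when $m_i=0$ and solve
\eqref{eq:unit} for $\bw_i$. The solution is nonnegative provided that
\begin{equation}\label{eq:cond}
 \text{each even orthogonal vertex $i$ has at most $g_i+2$ edges to vertices with $m_j=0$.}
\end{equation}
This always holds when the orthogonal vertices have valency at most two. As
applications we obtain the following.
\begin{itemize}
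\item In type $ADE$, $Z$ is a component of the fixed locus of
$g(z)\mapsto g(-z)^t$ in an affine Grassmannian slice.
\item For every good chain, $Z$ is a component of the intersection of a Slodowy
slice with a nilpotent orbit closure in $\mathfrak{so}(N)$ or $\mathfrak{sp}(N)$.
\item For every cycle, $Z$ is a component of a fixed locus in a bow variety.
\end{itemize}

The answer for chains was predicted by Gaiotto and Witten \cite{GW}. It was tested
on Hilbert series in \cite{CHMZ,CHZ}, and the need for a finite group was observed
in \cite{CHZ}. Finkelberg, Hanany and Nakajima have announced a treatment of
chains and cycles by orthosymplectic bow varieties (see \cite{Na}, and \cite{BFT}
for the underlying Satake equivalence). We claim no priority for those graphs.

The fixed loci in type $ADE$ were introduced by Lu, Wang and Weekes \cite{LWW}
under the name \emph{islices}. They conjectured that normalizations of
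top-dimensional components are Coulomb branches of orthosymplectic type.
Theorem~\ref{thm:main} proves a precise form of this prediction for split Satake
diagrams, with the dictionary \eqref{eq:osp}, \eqref{eq:unit}. The substitution in
\S\ref{ss:generic} is essentially the classical limit of their difference
operators. Monopole operators of such theories are related to $\imath$quantum
groups in \cite{SSWX}. As far as we know, the identification of the varieties is
new for all graphs other than chains and cycles, in particular in types $D$ and $E$.

We follow the method by which Nakajima and Takayama treated bow varieties
\cite[\S6]{NT}, which rests on the criterion \cite[Th.~5.26]{BFN1}. A normal
variety with equidimensional fibers over a configuration space is determined in
codimension one, and there factorization reduces it to a few local models. Two
points are different here. First, the dimension of the fibers is computed in
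\cite{NT} from the quiver description of a bow variety. We have no such
description, and use a degeneration with finitely many torus orbits instead.
Second, on the fixed locus a point can meet its own negative at the origin,
together with points that are frozen there. These collisions produce the numbers
$m_i$ and the group $\Gamma$.

\begin{Remark}
We do not treat quantizations, or involutions that permute the vertices. When
\eqref{eq:cond} fails we may have no partner, but Theorem~\ref{thm:osp} still
describes $\CC[\cM_C]$.
\end{Remark}

In \S\ref{sec:unitary} we define $\tau$ and estimate the dimension of fibers. In
\S\ref{sec:local} we introduce the local models and glue them to an algebra $B$.
We describe the fixed locus by $B$ in \S\ref{sec:fixed}, and $\cM_C$ by $B$ in
\S\ref{sec:osp}. The applications are in \S\ref{sec:appl}. We work over $\CC$, and
fixed loci carry the reduced structure.

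\section{Unitary quiver gauge theories}\label{sec:unitary}

\subsection{Coordinates and factorization}

Take a set $\mathsf P$ of indices, with $\bv_i$ indices at the vertex $i$, and
write $|p|$ for the vertex of $p$. Let $S=\CC[w_p\mid p\in\mathsf P]$ and
$\fS=\prod\fS_{\bv_i}$. Put
\[
 A_i(z)=\prod_{|p|=i}(z-w_p),\qquad \Pi_i(z)=z^{\bw_i}\prod_{j\sim i}A_j(z).
\]
Let $\Delta$ be the product of $w_p-w_q$ over ordered pairs $p\ne q$ at equal or
adjacent vertices. The group $\fS$ acts, by permuting indices, on
\[
 \cA^\circ=S[\Delta^{-1}][y_p^+,y_p^-]\big/\big(y_p^+y_p^--\Pi_{|p|}(w_p)\big).
\]
Orient $Q$. For $K\subset\mathsf P$, and $f\in S$ invariant under the stabilizer
$\fS_K$, put
\begin{gather}\label{eq:monopole}
 M_K^\pm(f)=\sum_{\sigma\in\fS/\fS_K}
 \sigma\Big(\frac{f\prod_{p\in K}y_p^\pm}{D_KE_K}\Big),\\ \notag
 D_K=\prod_{i\to j}\ \prod_{\substack{p,q\in K\\|p|=i,\ |q|=j}}(w_q-w_p),\qquad
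 E_K=\prod_{\substack{p\in K,\ q\notin K\\|p|=|q|}}(w_p-w_q).
\end{gather}
These are the dressed minuscule monopole operators. We use three known facts on
$\cA=\CC[\cM(\bv,\bw)]$.

\begin{description}
\item[(U1)] $\cA$ is the subalgebra of $(\cA^\circ)^{\fS}$ generated by the
elements \eqref{eq:monopole}. It is a finitely generated domain, free over
$S^{\fS}$. See \cite[Prop.~6.6, 6.8]{BFN1} and \cite[\S3]{We}.

\item[(U2)] (Factorization.) Let $\fp\subset S$ be a prime ideal. Divide
$\mathsf P$ into \emph{clusters}, putting $p,q$ together when $w_p-w_q\in\fp$. Let
$\fS_\fp\subset\fS$ be the subgroup preserving each cluster. Then $S_\fp\cA$ is
generated over $S_\fp$ by the expressions \eqref{eq:monopole} with $\fS_\fp$ in
place of $\fS$, with $K$ inside one cluster, and with invariant $f\in S_\fp$. This
is the localization theorem of \cite[\S5]{BFN1}, followed by (U1) for the theory
of each cluster.

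\item[(U3)] Grade $\cA^\circ$ by $\ZZ^{\mathsf P}$, with $\deg y_p^\pm=\pm e_p$.
For a dominant coweight $\lambda$, let $\cA_{\le\lambda}$ consist of the elements
whose components have degrees conjugate to dominant coweights $\le\lambda$. The
associated graded algebra $\gr\cA=\bigoplus\gr_\lambda$ is finitely generated, and
$\gr_\lambda\cong S^{\fS_\lambda}$ as an $S^\fS$-module \cite[\S6]{BFN1}.
\end{description}

Let $\varpi\colon\cM(\bv,\bw)\to\mathbb A^{\bv}=\Spec S^\fS$ be the projection. By
(U2), over $\Delta\ne0$ the variety $\cM(\bv,\bw)$ is the quotient of
$\Spec\cA^\circ$ by the free action of $\fS$. The torus $(\CC^\times)^I$ acts by
$y_p^\pm\mapsto t_{|p|}^{\pm1}y_p^\pm$.

\subsection{The involution}\label{ss:tau}

From now on $(\bv,\bw)$ is admissible. Define
\[
 \tau(w_p)=-w_p,\qquad\tau(y_p^\pm)=y_p^\mp .
\]
As $\Pi_i$ has even degree, this is an involution of $\cA^\circ$. It commutes with
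$\fS$ and takes $M_K^+(f)$ to $\pm M_K^-(\tau f)$. So it preserves $\cA$. Its fixed
locus in $\mathbb A^\bv$ is given by $A_i(-z)=(-1)^{\bv_i}A_i(z)$, and is an affine
space of dimension $|k|$.

\subsection{Dimension of fibers}

\begin{Proposition}\label{prop:fiber}
Every fiber of $\varpi\colon\cM(\bv,\bw)^\tau\to(\mathbb A^\bv)^\tau$ has dimension
at most $|k|$.
\end{Proposition}

\begin{proof}
Let $\mathfrak m\subset S^\fS$ be the ideal of a fixed point. Filter $\cA$ by the
sums of the $\cA_{\le\lambda}$ with $\sum_{\alpha>0}\langle\alpha,\lambda\rangle\le
d$, for $d\ge0$. The associated graded algebra is $\gr\cA$. Since $\tau$ negates
degrees, it takes $\cA_{\le\lambda}$ to $\cA_{\le\lambda^*}$, where $\lambda^*$ is
the dominant conjugate of $-\lambda$. In particular it preserves the filtration.

A quotient of $\cA$ has the same dimension as its associated graded algebra.
Indeed, its Rees algebra is finitely generated and flat over the line, and each
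component meets the special fiber because the filtration is nonnegative. So it is
enough to prove $\dim X^\tau\le|k|$ for
$X=\Spec(\gr\cA/\mathfrak m\gr\cA)$.

The algebra $\CC[X]$ is graded by $\ZZ^{\mathsf P}$, so the torus
$\mathbb T=(\CC^\times)^{\mathsf P}$ acts on $X$. By (U3) each graded piece has
dimension at most $|\fS|$. In a quotient by a homogeneous prime ideal, each graded
piece has dimension at most one. For if $a,b$ were linearly independent of the same
degree, then so would be $a^n,a^{n-1}b,\dots,b^n$ for all $n$. Hence every
irreducible invariant closed subset has a dense orbit, and $X$ consists of finitely
many orbits.

The involution $\tau$ normalizes $\mathbb T$, acting on its characters by the linear
map $\lambda\mapsto\lambda^*$. This map reverses the coordinates at each vertex and
changes their signs, so its fixed space has dimension
$\sum\lfloor\bv_i/2\rfloor=|k|$. An orbit containing a fixed point is a quotient
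torus of $\mathbb T$ with the induced involution. Its fixed locus has dimension at
most $|k|$.
\end{proof}

\section{Local models}\label{sec:local}

In this section $k_i,m_i$ are arbitrary nonnegative integers. We use the
\emph{signed indices} $p=(i,\pm a)$, $1\le a\le k_i$, and write $-p$ for the
opposite index. Let $R$ be the polynomial ring in variables $x_p$ subject to
$x_{-p}=-x_p$. Put
\[
 \Omega_i(z)=\prod_{j\sim i}\prod_{b=1}^{k_j}(z^2-x_{j,b}^2),\qquad
 \rho_i=\prod_{j\sim i}\prod_{b=1}^{k_j}\sqrt{-1}\,x_{j,b},
\]
so that $\rho_i^2=\Omega_i(0)$. Let $\FF$ be the algebra over $\Frac R$ generated by
elements $Y_p$ with the relations
\begin{equation}\label{eq:Y}
 Y_pY_{-p}=x_p^{2m_i-4}\,\Omega_i(x_p)\qquad(i=|p|).
\end{equation}
It is a Laurent polynomial ring in $|k|$ variables. The group $\fW$ of signed
permutations at all vertices acts on $\FF$ by permuting indices. Let
$\fW'\subset\fW$ be the subgroup fixing $\rho_i$ for every $i$ with $m_i=0$.

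\begin{Definition}\label{def:B}
Let $H\subset R$ be a prime of height one. We define an $R_H$-subalgebra
$B_H\subset\FF$ by the following generators.
\begin{itemize}
\item[(a)] If $H=(x_p-x_q)$ with $|p|=|q|$ and $q\ne\pm p$: all the $Y$'s, and
$(Y_p-Y_q)/(x_p-x_q)$.
\item[(b)] If $H=(x_p-x_q)$, with $|p|$ and $|q|$ joined by $d\ge1$ edges: all the
$Y$'s, and $Y_pY_q/(x_p-x_q)^d$, $Y_{-p}Y_{-q}/(x_p-x_q)^d$.
\item[(c)] If $H=(x)$ with $x=x_p$, $i=|p|$: the $Y_q$ with $q\ne\pm p$, and
\[
 \begin{cases}Y_p,\ Y_{-p}&\text{if }m_i\ge2,\\
 xY_p,\ xY_{-p},\ Y_p+Y_{-p}&\text{if }m_i=1,\\
 x^2Y_p,\ x^2Y_{-p},\ (x^2Y_p-\rho_i)/x&\text{if }m_i=0.\end{cases}
\]
\item[(d)] For any other $H$: all the $Y$'s.
\end{itemize}
We put $B=\bigcap_HB_H$.
\end{Definition}

\begin{Lemma}\label{lem:B}
Each $B_H$ is well defined and normal, and $\sigma B_H=B_{\sigma H}$ for
$\sigma\in\fW'$.
\end{Lemma}

\begin{proof}
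Let $h$ be a generator of $H$. Up to adjoining Laurent variables, $B_H$ has one of
three forms. In (d) it is $R_H$. In (b), and in (c) with $m_i\ge2$, it is
$R_H[\xi,\eta]/(\xi\eta-h^n)$ for some $n\ge0$. In the other cases it is
$R_H[U^{\pm1},\psi(U)/h]$, where the polynomial $\psi$ has simple nonzero roots
modulo $h$. Here
\[
 (U,\psi)=(Y_p/Y_q,\ U-1),\qquad(xY_p,\ U^2+\Omega_i(x)),\qquad(x^2Y_p,\ U-\rho_i)
\]
in (a), and in (c) with $m_i=1,0$ respectively. All these rings are normal.

It remains to see that $B_H$ does not change if we negate the indices used to
write $H$. In (a) this follows from \eqref{eq:Y}, whose right hand sides for $p$ and
$q$ agree modulo $H$. In (c) with $m_i=0$, put $U_\pm=x^2Y_{\pm p}$. Then
$U_+U_-=\Omega_i(x)\equiv\rho_i^2$ modulo $x^2$, so $U_--\rho_i$ is divisible by $x$
in $B_H$. The other cases are clear.
\end{proof}

\section{Fixed loci}\label{sec:fixed}

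In this section $Q$ need not be bipartite. We define $k,m$ by \eqref{eq:unit}.

\begin{Theorem}\label{thm:fixed}
The fixed locus $\cM(\bv,\bw)^\tau$ has dimension $2|k|$. The group
$\{\pm1\}^I\subset(\CC^\times)^I$ permutes its components of this dimension
transitively. The normalization of each of them is $\Spec B^{\fW'}$.
\end{Theorem}

\subsection{The generic part}\label{ss:generic}

We take for $\mathsf P$ the signed indices, together with one index $(i,0)$ for each
vertex with $\bv_i$ odd. Thus $\fW\subset\fS$. Put $\varepsilon_i=1$ if $\bv_i$ is
even and $\varepsilon_i=2$ if it is odd, and let
\[
 y_p=(\sqrt{-1}\,x_p)^{\varepsilon_{|p|}}Y_p,\qquad
 c_i=\begin{cases}-\rho_i&\text{if }m_i=0,\\0&\text{otherwise}.\end{cases}
\]
By \eqref{eq:unit} and \eqref{eq:Y},
\begin{equation}\label{eq:yy}
 y_py_{-p}=x_p^{\bw_i+o_i}\,\Omega_i(x_p)\qquad(i=|p|).
\end{equation}
Define $\varphi\colon\cA^\circ\to\FF$ by
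\[
 w_p\mapsto x_p,\quad y_p^\pm\mapsto y_{\pm p},\qquad
 w_{i,0}\mapsto0,\quad y_{i,0}^\pm\mapsto c_i .
\]
The relations hold by \eqref{eq:yy}, and because $m_i=0$ means that $\bv_i$ is odd
and $\bw_i=0$. We have $\varphi(\Delta)\ne0$, since vertices with odd $\bv$ are not
adjacent.

Let $Z=\Spec\varphi(\cA)\subset\cM(\bv,\bw)$. We have
$\varphi\tau=\varphi\sigma_0$, where $\sigma_0\in\fS$ exchanges all $p$ with $-p$.
Hence $Z$ is contained in the fixed locus.

\begin{Lemma}\label{lem:generic}
We have $\Frac\varphi(\cA)=(\Frac\FF)^{\fW'}$. Every component of
$\cM(\bv,\bw)^\tau$ of dimension at least $2|k|$ is a translate of $Z$ by
$\{\pm1\}^I$.
\end{Lemma}

\begin{proof}
The map $\varphi$ is $\fW'$-equivariant, so $\varphi(\cA)\subset\FF^{\fW'}$. Suppose
that two general points $(x,Y)$ and $(x',Y')$ have the same image in $Z$. Then the
corresponding points of $\Spec\cA^\circ$ differ by some $\sigma\in\fS$. The $x_p$ are
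distinct and nonzero, so $\sigma\in\fW$. Comparing the coordinates $y_{i,0}^+$, we
get $\sigma\in\fW'$. This proves the first assertion, and shows $\dim Z=2|k|$.

By Proposition~\ref{prop:fiber}, a component of dimension at least $2|k|$ dominates
$(\mathbb A^\bv)^\tau$. Lift its general point to $\Spec\cA^\circ$ so that
$w_{-p}=-w_p$ and $w_{i,0}=0$. Then $\tau$ and $\sigma_0$ agree on the lift. Hence
$y_p^-=y_{-p}^+$, and $y_{i,0}^+=y_{i,0}^-$ is a square root of $\Pi_i(0)$, that is,
$\pm c_i$. We can make all these signs positive by an element of $\{\pm1\}^I$.
\end{proof}

\subsection{Collisions}

For a prime $H\subset R$ of height one, let $C_H=R_H\,\varphi(\cA)\subset\FF$.

\begin{Proposition}\label{prop:local}
The integral closure of $C_H$ in $\Frac\FF$ is $B_H$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:B} it is enough to show that $C_H\subset B_H$ and that this
extension is integral. We apply (U2) to $\fp=S\cap\varphi^{-1}(H)$. Then $C_H$ is
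generated over $R_H$ by the images of the elements attached to subsets $K$ of
clusters. We call these images \emph{contributions}. Replacing $M^+$ by $M^-$ only
exchanges $y_p$ with $y_{-p}$ in them, up to sign.

A cluster $\{p\}$ contributes $y_{\pm p}$, which are unit multiples of $Y_{\pm p}$
over $R_H$. An index which has no equal or adjacent vertex in its cluster only
multiplies contributions by its own $y_{\pm p}$ or $c_j$. In particular, the indices
$(j,0)$ give nothing new unless $H=(x_p)$. This settles case (d) of
Definition~\ref{def:B}.

\smallskip
(a) The new clusters are $\{p,q\}$ and $\{-p,-q\}$. They contribute $y_py_q$ and
$(hy_p-h'y_q)/(x_p-x_q)$ with $h\equiv h'$ modulo $H$, and the same expressions for
$-p,-q$. Taking $f=1$ and $f=w_p$, we see that they generate the same ring as
$y_{\pm p}$, $y_{\pm q}$ and $(y_{\pm p}-y_{\pm q})/(x_p-x_q)$. Since $y_p/Y_p$ and
$y_q/Y_q$ agree modulo $H$, we get $C_H=B_H$.

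\smallskip
(b) The subsets $\{p\},\{q\},\{p,q\}$ and their negatives contribute the generators
of $B_H$, up to units. So $C_H=B_H$.

\smallskip
(c) Let $H=(x)$, $x=x_p$, $i=|p|$. The cluster at the origin consists of $\pm p$ and
all the indices $(j,0)$.

\emph{Suppose that $\bv_i$ is even.} Let $K$ be a subset of this cluster, and let
$d\le o_i$ be the number of edges from $i$ to vertices $j$ with $(j,0)\in K$. The
product of these $c_j$ is divisible by $x^d$. Up to a unit, $\varphi(D_K)$ is $1$,
$x^d$ or $x^{2d}$, according as $K$ contains none, one or both of $\pm p$.

If it contains none or both, then $E_K$ is a unit. The contribution lies in $R_H$,
because $y_py_{-p}$ is divisible by $x^{o_i}$. If it contains one, the contribution
is
\[
 (hy_p-h'y_{-p})/x,\qquad h,h'\in R_H .
\]
For $m_i\ge2$ this lies in $B_H$, since $y_{\pm p}/x$ is a constant multiple of
$Y_{\pm p}$. For $m_i=1$ we have $o_i=0$. Then $h\equiv h'$ modulo $x$, and the
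contribution again lies in $B_H$. Thus $C_H\subset B_H$.

Conversely, $K=\{p\}$ with $f=1$ and $f=w_p$ gives
\begin{equation}\label{eq:two}
 Y_p+Y_{-p}\in C_H,\qquad x(Y_p-Y_{-p})\in C_H .
\end{equation}
For $m_i=1$ this shows $C_H=B_H$. For $m_i\ge2$ we have $Y_pY_{-p}\in R_H$, so
$Y_{\pm p}$ are the roots of a monic quadratic polynomial over $C_H$.

\emph{Suppose that $\bv_i$ is odd.} No other index $(j,0)$ is at a vertex adjacent
to $i$, so we may assume $K\subset\{p,(i,0),-p\}$. For $|K|=1$ it is enough to take
$f=1,w_p,w_p^2$. The contributions are
\begin{equation}\label{eq:three}
 \frac{y_p+y_{-p}-2c_i}{2x^2},\qquad\frac{y_p-y_{-p}}{2x},\qquad\frac{y_p+y_{-p}}2,
\end{equation}
where now $y_{\pm p}=-x^2Y_{\pm p}$. The case $|K|=3$ contributes elements of $R_H$.

The case $|K|=2$ gives nothing new. If $m_i\ge1$, then $c_i=0$, and the only
surviving term is an $R_H$-multiple of $y_py_{-p}/x^2\in R_H$. If $m_i=0$, then
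$y_q^+y_q^-$ is a unit of $S_\fp$ for each of the three indices. So an element with
$|K|=2$ is the product of one with $|K|=3$ and one of the opposite sign with $|K|=1$.

For $m_i\ge1$, the elements \eqref{eq:three} generate the same ring as those in
\eqref{eq:two}, and we conclude as before. For $m_i=0$ they are constant multiples of
\[
 \frac{U_++U_--2\rho_i}{x^2},\qquad\frac{U_+-U_-}x,\qquad U_++U_-,
\]
with $U_\pm=x^2Y_{\pm p}$. The last two lie in $B_H$ by the proof of
Lemma~\ref{lem:B}. So does the first, since
\[
 U_++U_--2\rho_i=U_+^{-1}\big((U_+-\rho_i)^2+\Omega_i(x)-\rho_i^2\big).
\]
Conversely, $U_\pm$ and $(U_+-\rho_i)/x$ are $R_H$-linear combinations of the three
elements. Hence $C_H=B_H$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixed}}

The first two assertions follow from Lemma~\ref{lem:generic}. Let $C$ be the integral
closure of $\varphi(\cA)$ in $\Frac\FF$. It is finite over $\varphi(\cA)$, and
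$C^{\fW'}$ is the normalization of $\varphi(\cA)$. It contains $R$, as $x_p$ is a root
of $\varphi(A_{|p|}(z))$.

The variety $\Spec C$ is normal of dimension $2|k|$. By Proposition~\ref{prop:fiber}
its fibers over $\Spec R$ have dimension at most $|k|$. Therefore no divisor of
$\Spec C$ maps into a subset of codimension two, and
\[
 C=\bigcap_HC\otimes_RR_H .
\]
Integral closure commutes with localization, so $C\otimes_RR_H=B_H$ by
Proposition~\ref{prop:local}. Thus $C=B$. \qed

\section{Orthosymplectic Coulomb branches}\label{sec:osp}

We return to $(G,\bM)$, and define $k,m$ by \eqref{eq:osp}. Let $T\subset G$ be the
standard maximal torus, so that $\CC[\mathfrak t]=R$. The Weyl group $W$ is a normal
subgroup of $\fW$, with quotient $(\ZZ/2)^{I_e}$. If $m_i=0$, then $i$ is symplectic
and its neighbors are even orthogonal, so $\rho_i$ is a constant times a product of
Pfaffians. Hence
\begin{equation}\label{eq:Gamma}
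 W\subset\fW',\qquad\fW'/W=\Gamma .
\end{equation}

\begin{Theorem}\label{thm:osp}
There is an isomorphism $\CC[\cM_C]\cong B^W$ of $R^W$-algebras.
\end{Theorem}

\subsection{Coordinates}

For a Levi subgroup $L\supset T$ with Weyl group $W_L$, let $\cA_L$ be the Coulomb
branch algebra of $(L,\bM)$, tensored with $R$ over $R^{W_L}$. We use the following
properties of the construction \cite[\S4]{BDFRT}.
\begin{description}
\item[(O1)] $\cA_G$ is commutative and free over $R$, and $\CC[\cM_C]=\cA_G^W$.
\item[(O2)] There are $W_L$-equivariant homomorphisms $\cA_L\to\cA_G$, compatible
with those from $\cA_T$. They become isomorphisms after inverting the roots of $G$
that are not roots of $L$.
\item[(O3)] If $\bM=\bN\oplus\bN^*$ as an $L$-module, then $\cA_T\to\cA_L$ is the
homomorphism defined in \cite{BFN1} for $(L,\bN)$.
\end{description}
The ring object for $L$ is the $!$-restriction of the one for $G$, and (O2) is the
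localization theorem, as in \cite[\S5]{BFN1}.

In the situation of (O3), $\cA_L$ is a subalgebra of the Laurent ring
$\bigoplus_\lambda\Frac(R)\,u^\lambda$, where $\lambda$ runs over coweights of $T$ and
$W_L$ permutes the $u^\lambda$. We have
\begin{equation}\label{eq:abel}
 \cA_T=\bigoplus_\lambda R\,r^\lambda,\qquad
 r^\lambda=u^\lambda\prod_{\chi}\chi^{\max(0,-\langle\chi,\lambda\rangle)},
\end{equation}
where $\chi$ runs over the weights of $\bN$. After localizing at $H$, the subalgebra
$\cA_L$ depends only on the weights that lie in $H$ \cite[\S\S4, 5]{BFN1}.

Over $T$ we can always choose $\bN$. Let $e_p$ be the coweight dual to $x_p$, with
$e_{-p}=-e_p$. Then $r^{e_p}r^{-e_p}=\pm x_p^{g_i}\Omega_i(x_p)$. Put $n_i=2,1,0$ in the
three cases of \eqref{eq:osp}, so that $g_i-2n_i=2m_i-4$. We can thus choose constant
multiples $Y_p$ of $r^{e_p}/x_p^{n_i}$ that satisfy \eqref{eq:Y}. By (O2) this gives
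\begin{equation}\label{eq:ident}
 \cA_G\otimes_R\Frac R\cong\FF .
\end{equation}
The choice is unique up to a rescaling $Y_p\mapsto e_p(t)Y_p$ by an element $t$ of the
dual torus $T^\vee$. If $H$ is not generated by a root, then (O2) and \eqref{eq:abel}
show that $(\cA_G)_H=B_H$ for every choice.

\subsection{Rank one}

Let $\alpha$ be a root, $s$ its reflection, and $H=(\alpha)$. We say that a choice of
\eqref{eq:ident} is \emph{adapted} to $\alpha$ if $s$ acts on $\FF$ as in
\S\ref{sec:local} and $(\cA_G)_H^s=B_H^s$.

\begin{Lemma}\label{lem:rankone}
There is a choice adapted to $\alpha$. It remains adapted after rescaling by any
$t\in T^\vee$ with $\alpha^\vee(t)=1$.
\end{Lemma}

\begin{proof}
Let $L$ be the Levi subgroup with roots $\pm\alpha$, and let $\xi$ be a general
cocharacter of its center. Up to a trivial summand, $\bM^\xi$ is zero if
$\alpha=x_p-x_q$ with $q\ne\pm p$. If $\alpha$ is proportional to $x_p$, it is the sum
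of $g_i$ copies of the standard representation of $\SL(2)$ or $\SO(3)$. As $g_i$ is
even, (O3) applies to $L$: take for $\bN$ the positive $\xi$-weight spaces and half of
$\bM^\xi$. For the pairs of indices not involved in $\alpha$ we choose the $Y$'s in any
way. They are fixed by $s$, and are Laurent variables in $(\cA_L)_H=(\cA_G)_H$. We omit
them below.

\emph{The case $\alpha=x_p-x_q$.} Here $L$ is the product of $\GL(2)$ and a torus. The
local ring is that of the pure theory,
$R_H[u^{\pm e_p},u^{\pm e_q},(u^{e_p}-u^{e_q})/\alpha]$; see \cite{BFM} and
\cite[\S\S6.5.5, 6.8]{NT}. Choose $Y_q=s(Y_p)$. Then $Y_p/u^{e_p}$ and $Y_q/u^{e_q}$
are units of $R_H$ exchanged by $s$, so they agree modulo $H$. The local ring is
therefore $B_H$.

In the remaining cases $H=(x)$ with $x=x_p$, and $L$ is the product of $\SL(2)$ or
$\SO(3)$ with a torus. We scale $Y_p$ so that $Y_{-p}=s(Y_p)$. This determines $Y_p$ up
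to sign.

\emph{The case $m_i=0$.} The local ring is that of the pure $\SL(2)$ theory,
$R_H[u^{\pm1},(u-1)/x]$ with $u=u^{e_p}$ \cite{BFM}. We have $x^2Y_p=\nu u$ for a unit
$\nu\in R_H$, and $\nu\,s(\nu)=\Omega_i(x)$. Thus $\nu\equiv\pm\rho_i$ modulo $x$.
Choose the sign of $Y_p$ so that $\nu\equiv\rho_i$. Then the local ring is $B_H$.

\emph{The case $m_i\ge1$.} By \cite[Prop.~6.8]{BFN1}, the ring $(\cA_L)_H^s$ is
generated over $R_H^s$ by classes supported on the closure of the orbit of $e_p$. These
have the form
\[
 fY_p+s(fY_p)+h,\qquad f\in R_H,\quad h\in(\Frac R)^s,
\]
and every $f$ occurs. For $\SO(3)$ the coweight is minuscule and $h=0$. For $\SL(2)$,
the element $Y_p$ is a unit times $x^{m_i-2}u$. As $m_i\ge1$, the sum $fY_p+s(fY_p)$
lies in the algebra of the pure theory. So does the whole class. Hence $h$ lies in that
algebra too, and $h\in R_H^s$. In both cases $(\cA_L)_H^s$ is generated over $R_H^s$ by
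$Y_p+Y_{-p}$ and $x(Y_p-Y_{-p})$. By Definition~\ref{def:B}(c), the same elements
generate $B_H^s$.

Finally, $\alpha^\vee(t)=1$ means $e_p(t)=e_q(t)$ in the first case, $e_p(t)=1$ for
$\SL(2)$, and $e_p(t)=\pm1$ for $\SO(3)$. Such a rescaling commutes with $s$ and
preserves $B_H$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:osp} and~\ref{thm:main}}

The simple coroots are linearly independent. Hence the map from $T^\vee$ to the product
of copies of $\CC^\times$ which they define is surjective. By Lemma~\ref{lem:rankone}
there is one choice of \eqref{eq:ident} adapted to all simple roots. For this choice $W$
acts on $\FF$ as in \S\ref{sec:local}. By Lemma~\ref{lem:B} and \eqref{eq:Gamma}, the
choice is adapted to every root.

So an element of $\FF^W$ lies in $(\cA_G)_H$ if and only if it lies in $B_H$, for every
$H$. By (O1), $\cA_G$ is the intersection of its localizations $(\cA_G)_H$. Therefore
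$\CC[\cM_C]=B^W$, which is Theorem~\ref{thm:osp}.

For a partner $(\bv,\bw)$, the algebra $B$ in Theorem~\ref{thm:fixed} is the same, and
\[
 \CC[Z]=\varphi(\cA)\subset B^{\fW'}=(B^W)^\Gamma\subset B^W=\CC[\cM_C].
\]
The first inclusion is the normalization, and the second is finite. This proves
Theorem~\ref{thm:main}. The extension of function fields is generated by the Pfaffians
$\prod_bx_{j,b}$, $j\in I_e$, since their common stabilizer in $\fW'$ is $W$. \qed

\begin{Remark}\label{rem:grading}
The grading of the monopole formula gives degree $2$ to $w_p$ and $x_p$. It gives equal
degrees to $y_p^+$ and $y_p^-$, and to $Y_p$ and $Y_{-p}$. These degrees are then fixed
by the defining relations, and all the maps above are homogeneous.
\end{Remark}

\section{Applications}\label{sec:appl}

\subsection{Slices in the affine Grassmannian}

Let $Q$ be of type $ADE$, and let $\mathsf G$ be the adjoint group of this type. Let
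$\mathsf U,\mathsf T,\mathsf U^-$ be the factors of its big cell. Put
$\lambda=\sum\bw_i\omega_i$ and $\mu=\lambda-\sum\bv_i\alpha_i$. By
\cite[Th.~3.10, \S2(xi), App.~B]{BFN2}, up to a diagram automorphism $\cM(\bv,\bw)$ is
\[
 \overline{\mathcal W}{}^\lambda_\mu=
 \mathsf U_1[[z^{-1}]]\,\mathsf T_1[[z^{-1}]]\,z^\mu\,\mathsf U_1^-[[z^{-1}]]\ \cap\
 \overline{\mathsf G[z]z^\lambda\mathsf G[z]} .
\]
The subscript $1$ means that the value at $z=\infty$ is the identity. The $i$th simple
root takes the value $\Pi_i(z)/A_i(z)^2$ on the diagonal factor. The simple root
coordinates of the two unipotent factors are, up to signs,
\[
 \sum_{|p|=i}\frac{y_p^\pm}{(z-w_p)A_i'(w_p)} .
\]

For admissible $(\bv,\bw)$ the coweight $\mu$ is even. So $\theta(g)(z)=g(-z)^t$ is an
involution of $\overline{\mathcal W}{}^\lambda_\mu$, where $t$ is the Chevalley
anti-involution. Its fixed locus is the split islice of \cite{LWW}.

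\begin{Corollary}\label{cor:ADE}
In type $ADE$, the variety $\cM_C/\Gamma$ is the normalization of any component of
maximal dimension of $(\overline{\mathcal W}{}^\lambda_\mu)^\theta$, where $\lambda,\mu$
come from a partner.
\end{Corollary}

\begin{proof}
By the formulas above, $\theta$ acts as $w_p\mapsto-w_p$ and
$y_p^+\mapsto a_{|p|}y_p^-$ for some $a\in(\CC^\times)^I$. Since $\tau$ inverts this
torus, $\theta$ is conjugate to $\tau$ by a square root of $a^{\pm1}$. Now apply
Theorem~\ref{thm:main}.
\end{proof}

\subsection{Chains and nilpotent orbits}

Let $Q$ be of type $A_{n-1}$. A partner always exists. As in \cite[\S7.4]{NT}, we regard
$\lambda,\mu$ as elements of $\ZZ^n$, with $\lambda_i=\sum_{j\ge i}\bw_j$ and
$\mu_n=\bv_{n-1}$. Let $N=|\lambda|=|\mu|$. From \eqref{eq:unit},
\[
 \mu_i-\mu_{i+1}=2m_i-2+2\sum_{j\sim i}k_j-4k_i .
\]
By \eqref{eq:osp}, these numbers are nonnegative exactly when each $\Sp(2k)$ sees at
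least $2k+1$ flavors and each $\SO(r)$ sees at least $r-1$. This is the condition for
the theory to be \emph{good} in \cite{GW}, and we assume it. Then $\mu$ is a partition,
and its $n$ entries have the same parity.

Let $\mathfrak k=\mathfrak{so}(N)$ if they are odd, and $\mathfrak k=\mathfrak{sp}(N)$ if
they are even. Let $\mathcal S_\mu\subset\mathfrak k$ be the Slodowy slice at a nilpotent
element of type $\mu$. Let $\overline{\mathcal O}_\lambda$ be the set of nilpotent
elements of $\mathfrak k$ of Jordan type $\le\lambda$. It is the closure of one orbit of
the isometry group, namely the orbit given by the collapse of $\lambda$
\cite[\S6.3]{CM}.

\begin{Theorem}\label{thm:chain}
For a good chain, $\cM_C/\Gamma$ is the normalization of an irreducible component of
$\mathcal S_\mu\cap\overline{\mathcal O}_\lambda$.
\end{Theorem}

The variety $\mathcal S_\mu\cap\overline{\mathcal O}_\lambda$ is equidimensional, by
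transversality. So the theorem follows from Corollary~\ref{cor:ADE} and the next lemma. A
statement of this kind is in \cite{LWW}, building on \cite{MV}. We include a proof, using
the Lax matrix of \cite{DKV}.

\begin{Lemma}
We have $(\overline{\mathcal W}{}^\lambda_\mu)^\theta\cong
\mathcal S_\mu\cap\overline{\mathcal O}_\lambda$.
\end{Lemma}

\begin{proof}
Lift the slice to $\GL(n)$. It consists of the polynomial matrices in
$\mathsf U_1\mathsf T_1z^\mu\mathsf U_1^-$ whose cokernel is a nilpotent $\CC[z]$-module
of type $\le\lambda$. The involution becomes $\theta(g)=(-1)^{\mu_1}g(-z)^t$. A polynomial
matrix in $\mathsf U_1\mathsf T_1z^\mu\mathsf U_1^-$ belongs to the affine space
\[
 \mathcal X=\{g\mid g_{ii}\text{ is monic of degree }\mu_i,\quad
 \deg g_{ij}<\min(\mu_i,\mu_j)\text{ for }i\ne j\}.
\]
Zero entries of $\mu$ only add an identity block, so we may discard them.

Give $\CC^N$ a basis $\epsilon_{i,a}$, $1\le a\le\mu_i$, and let
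$e\,\epsilon_{i,a}=\epsilon_{i,a+1}$. Complete $e$ to an $\mathfrak{sl}(2)$-triple
$(e,h,f)$ preserving the blocks. The form
$(\epsilon_{i,a},\epsilon_{j,b})=(-1)^a\delta_{ij}\delta_{a+b,\mu_i+1}$ is invariant
under the triple, and defines $\mathfrak k$. Let $\iota\colon\CC^n\to\CC^N$ be given by
the vectors $\epsilon_{i,1}$, and $\pi\colon\CC^N\to\CC^n$ by the coefficients of the
$\epsilon_{i,\mu_i}$. For $X=e+x$ in the Slodowy slice $e+\mathfrak z(f)$ of
$\mathfrak{gl}(N)$, put
\[
 g_X(z)=\big(\pi(z-X)^{-1}\iota\big)^{-1}.
\]
The block of $z-X$ from $\operatorname{Ker}\pi$ to $\operatorname{Coker}\iota$ is
invertible over $\CC[z]$, since $e$ gives an isomorphism and $z-x$ does not raise
$h$-weights. The matrix $g_X$ is the Schur complement of this block. So it is polynomial,
and its cokernel is $\CC^N$ with $z$ acting as $X$. Since
$\pi_i(v)=-(\epsilon_{i,1},v)$, we also have
\[
 g_{-X^*}(z)=(-1)^{\mu_1}g_X(-z)^t .
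\]

Give $z$ weight one, and give the slice its Kazhdan grading, normalized to have positive
integer weights. The entry $(g_X)_{ij}$ has weight $(\mu_i+\mu_j)/2$, and $g_e=z^\mu$. So
$z^{-\mu/2}g_Xz^{-\mu/2}=1+O(z^{-1})$, and $g_X$ has a Gauss decomposition with diagonal
factor in $\mathsf T_1z^\mu$. Splitting off the polynomial parts of the unipotent factors,
we write uniquely
\[
 g_X=a\,\bar g_X\,b,\qquad a\in\mathsf U[z],\quad b\in\mathsf U^-[z],\quad
 \bar g_X\in\mathsf U_1\mathsf T_1z^\mu\mathsf U_1^- .
\]
Then $\bar g_X\in\mathcal X$, it has the same cokernel as $g_X$, and
$\bar g_{-X^*}=\theta(\bar g_X)$.

The part of $(g_X)_{ij}$ linear in $x$ is
$-\sum_{a,b}x_{(i,a),(j,b)}z^{\mu_j-b+a-1}$. For $x\in\mathfrak z(f)$ it has degree less
than $\min(\mu_i,\mu_j)$, so it is also the linear part of $(\bar g_X)_{ij}$. Its
coefficients are, up to sign, the trace pairings of $x$ with the Toeplitz basis of
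$\mathfrak z(e)$. The pairing between $\mathfrak z(f)$ and $\mathfrak z(e)$ is perfect.
Thus $X\mapsto\bar g_X$ is a homogeneous map of positively graded affine spaces with
invertible linear part. It is therefore an isomorphism onto $\mathcal X$. Now restrict to
type $\le\lambda$ and take fixed points.
\end{proof}

For the full nilpotent cone $\mathcal N$, neither $\Gamma$ nor the normalization is
needed.

\begin{Corollary}
Let $\mu$ be a partition of $N$ into $n\ge2$ odd parts, and put
$\bv_i=\mu_{i+1}+\dots+\mu_n$. Consider the chain whose $i$th gauge group is the Langlands
dual of $\SO(\bv_i)$, with $\dim F_1=2\lfloor N/2\rfloor$ and all other $F_i$ zero. Then
$\cM_C\cong\mathcal S_\mu\cap\mathcal N\subset\mathfrak{so}(N)$.
\end{Corollary}

\begin{proof}
The pair $\bv$, $\bw=(N,0,\dots,0)$ is a partner, and $\lambda=(N)$. The equations for
$\Gamma$ are $\gamma_{n-2}=0$, $\gamma_{n-4}+\gamma_{n-2}=0$, and so on. Hence $\Gamma$ is
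trivial. The variety $\mathcal S_\mu\cap\mathcal N$ is irreducible and normal
\cite[\S5]{Pr}.
\end{proof}

By Remark~\ref{rem:grading} and the proof of the lemma, this isomorphism takes the grading
of the monopole formula to the Kazhdan grading.

\begin{Example}
Take $\SO(2)$ with $\dim F=g\ge2$. Then $\cM_C$ is the surface $\xi\eta=x^g$, of type
$A_{g-1}$.

Regard the theory as a chain with one vertex. Then $\bv=2$, $\bw=g+2$, and $\Gamma=\ZZ/2$.
We get the subregular slice in the nilpotent cone of $\mathfrak{sp}(g+2)$. This is the
singularity $D_{g/2+2}$, which is indeed a quotient of $A_{g-1}$ by $\ZZ/2$.

Now add a vertex $\Sp(0)$ at each end. Then $\bv=(1,2,1)$, $\bw=(0,g,0)$, and $\Gamma$ is
trivial. We have $\lambda=(g,g)$ and $\mu=(g-1,g-1,1,1)$ in $\mathfrak{so}(2g)$. The slice
is the union of two copies of $A_{g-1}$, in agreement with \cite{KP}. So the passage to a
component in Theorem~\ref{thm:chain} cannot be avoided.
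\end{Example}

\subsection{Cycles and bow varieties}

If $Q$ is a cycle, condition \eqref{eq:cond} again holds. The variety $\cM(\bv,\bw)$ is
then a bow variety with balanced dimension vector \cite[\S6.8]{NT}.
Theorem~\ref{thm:main} gives the following.

\begin{Corollary}
For an orthosymplectic theory on a cycle, $\cM_C/\Gamma$ is the normalization of a
component of the fixed locus of an involution on a balanced bow variety of affine type $A$.
\end{Corollary}

\end{document}
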